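# Strong rational connectedness of log Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhang proved that any two points of a complex log Fano variety $X$ lie on a rational curve. We show that any finite set of points of $X$, singular or not, lies on a rational curve which otherwise stays in the smooth locus. We also determine exactly which germs can be prescribed to arbitrary order at these points: the only obstruction lies in $\pi_1(X_{\rm reg})$. The main step holds in every characteristic and answers a question of Kollár: a smooth quasi-projective variety containing one very free rational curve contains one through every point.

## 1. Introduction

Varieties are irreducible, quasi-projective and of positive dimension. A normal complex projective variety $X$ is *log Fano* if there is an effective $\mathbb Q$-divisor $D$ such that $(X,D)$ is klt and $-(K_X+D)$ is nef and big.

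A morphism $f:\mathbb P^1\to U$ to a smooth variety is *very free* if $f^*T_U$ is ample. The variety $U$ is *strongly rationally connected* [HT] if every point of $U$ lies on a very free curve in $U$.

### Previous results

* **Curves in $X$.** Zhang [Zh] proved that any two points of a log Fano variety lie on a rational curve; see also Hacon–McKernan [HM]. These results do not control how the curve meets the singular locus.
* **Curves in $X_{\rm reg}$ through general points.** Keel–McKernan [KM] found very free curves in $X_{\rm reg}$ for surfaces, and Jovinelly–Lehmann–Riedl did so for terminal Fano threefolds (see [JLR]). Recently Z. Xu [ZX] did so for all klt Fano varieties, using the logarithmic bend-and-break of Chen–Tseng [CT1]. Chen–Tseng [CT2] proved that two general points of a klt weak log Fano orbifold are joined by a Campana rational curve.
* **Curves in $X_{\rm reg}$ through arbitrary points.** C. Xu [CX] proved that $X_{\rm reg}$ is strongly rationally connected for log del Pezzo surfaces, as conjectured by Hassett–Tschinkel. Chen–Shokurov [CS] treated toric varieties and recorded the expectation that this holds for all log Fano varieties.

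For a smooth proper variety, one passes from general points to all points by degenerating curves. Without properness the limit can leave the variety. Kollár asked whether the conclusion still holds [K1, IV.3.9.5]. To my knowledge, both this question and the log Fano case in dimension at least three were open.

### New results

Let $U\subset X$ be Zariski open, and let $\gamma:(C,p)\to X$ be a holomorphic germ of a curve, not contained in $X\setminus U$. A small positively oriented circle around $p$ defines a conjugacy class $c(\gamma)\subset\pi_1(U)$.

**Theorem A.** *Let $X$ be a log Fano variety. Let $Z\supset \operatorname{Sing}X$ be a closed subset of codimension at least two, and put $U=X\setminus Z$. Let $P=\{p_1,\dots,p_r\}\subset\mathbb P^1$ consist of $r\ge1$ distinct points.*

1. *For any $x_1,\dots,x_r\in X$ there is a nonconstant $f:\mathbb P^1\to X$ with $f(p_i)=x_i$ and $f(\mathbb P^1\setminus P)\subset U$.*
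2. *Every finite subset of $U$ lies on a very free curve in $U$. In particular, $X_{\rm reg}$ is strongly rationally connected.*
3. *Let $\gamma_i:(\mathbb P^1,p_i)\to X$ be holomorphic germs not contained in $Z$. They can be simultaneously matched to any finite order by morphisms $f:\mathbb P^1\to X$ with $f(\mathbb P^1\setminus P)\subset U$ if and only if*
$$1\in c(\gamma_1)\cdots c(\gamma_r)\quad\text{in }\pi_1(U)=\pi_1(X_{\rm reg}).$$

The condition in (3) is automatic when $X_{\rm reg}$ is simply connected, but it can fail in general. For example, the smooth locus of the cubic surface $\{xyz=w^3\}=\mathbb P^2/\mu_3$ has fundamental group $\mathbb Z/3$. The germ of the line $\{x=w=0\}$ at a singular point has nontrivial class.

Theorem A follows from Z. Xu's theorem and the next two results, which need no Fano hypothesis.

**Theorem B.** *Let $X$ be a variety over an algebraically closed field $k$ of any characteristic. Let $U\subset X$ be a smooth open subset containing a very free curve. Let $P=\{p_1,\dots,p_r\}\subset\mathbb P^1(k)$ consist of $r\geq1$ distinct points, and let $x_1,\dots,x_r\in X(k)$. Then there is a nonconstant $f:\mathbb P^1\to X$ with*
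$$f(p_i)=x_i,\qquad f(\mathbb P^1\setminus P)\subset U.$$
*If all $x_i$ lie in $U$, then $f$ can be chosen very free. In particular, $U$ is strongly rationally connected.*

**Theorem C.** *Let $U\subset X$ be as in Theorem B, with $k=\mathbb C$. Let $C$ be a smooth projective curve of genus $g$, and let $P=\{p_1,\dots,p_r\}\subset C$ consist of $r\ge1$ distinct points. Let $\gamma_i:(C,p_i)\to X$ be holomorphic germs not contained in $X\setminus U$. The following are equivalent.*

* (i) *For every $m$ there is a morphism $f:C\to X$ with $f(C\setminus P)\subset U$ which has the same $m$-jet as $\gamma_i$ at each $p_i$.*
* (ii) *There are $a_j,b_j\in\pi_1(U)$ and $s_i\in c(\gamma_i)$ with $[a_1,b_1]\cdots[a_g,b_g]\,s_1\cdots s_r=1$.*

Corollary 3.1 gives a version for Campana curves. Theorems B and C use only classical results. The recent preprint [ZX] is used only to supply one very free curve in Theorem A.

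### The method

Let $\tau_z(u)$ be a family of very free curves, parametrized by $z$ in an annulus around $|z|=1$. For large $N$, the map
$$z\longmapsto \tau_z(z^N)$$
is exponentially close to $\tau_z(0)$ near the inner boundary and to $\tau_z(\infty)$ near the outer boundary. It never leaves $U$. We use it as a neck joining two analytic curves, and remove the small mismatch by a fixed point argument. No limit of rational curves is taken, so properness is not needed.

Several ingredients have precedents:

* Gournay [Go] grafts spheres to prove Runge theorems.
* Roth–Starr [RS] use rational curves over $k((z))$ to approximate sections.
* The splitting arguments below are standard in rigid patching and in Oka theory [Fo].
* Lemma 5.1 adapts Kollár's combs with conjugate teeth [K2, K3].

For smooth *projective* morphisms with rationally connected fibres, approximation with jet interpolation was recently proved by Du–Guo–Xie [DGX]; see also [ADGWX] and [Wu]. I claim no priority for analytic gluing as such. The point here is that $U$ is not proper, and nothing is assumed about curves through the prescribed points.

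## 2. Notation, and the deduction of Theorem A

Let $n=\dim U$. Let $T\subset\operatorname{Hom}(\mathbb P^1,U)$ be the open subscheme of very free maps, with universal map $\Phi:T\times\mathbb P^1\to U$. Put $e_0=\Phi(\cdot,0)$ and $e_\infty=\Phi(\cdot,\infty)$. The morphism
$$e=(e_0,e_\infty):T\to U\times U$$
is smooth [K1, II.3.5]. The connected components of $T$ are therefore smooth varieties. Each is stable under reparametrization by $\mathrm{PGL}_2$.

We use the following result.

**Theorem (Z. Xu [ZX, Theorem 1.1 and Corollary 1.2]).** *If $Y$ is a complex projective klt variety with $-K_Y$ ample, then $Y_{\rm reg}$ contains a very free curve.*

*Proof of Theorem A.* By Theorems B and C, it suffices to find one very free curve in $U$.

Let $X'\to X$ be a small $\mathbb Q$-factorialization. The base point free theorem gives a big boundary $\Delta$ on $X'$ with $(X',\Delta)$ klt and $K_{X'}+\Delta\sim_{\mathbb Q}0$. For small rational $\varepsilon>0$, the pair $(X',(1+\varepsilon)\Delta)$ is klt with big log canonical divisor. By [BCHM, Theorem 1.2] it has a log canonical model $Y$. The pair $(Y,(1+\varepsilon)\Delta_Y)$ is klt, and
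$$K_Y+(1+\varepsilon)\Delta_Y\sim_{\mathbb Q}-\varepsilon K_Y$$
is ample. So $Y$ is a klt Fano variety.

The map $X\dashrightarrow Y$ is a birational contraction. Hence some open subset $Y^\circ\subset Y$, with complement of codimension at least two, is isomorphic to an open subset of $U$. A general deformation of a very free curve in $Y_{\rm reg}$ lies in $Y^\circ$ [K1, II.3.7]. ∎

## 3. Proof of Theorem B

By adding one more pair $(p,x)$ with $x\in U$ and $x\ne x_1$, we make nonconstancy automatic. Fix a $k$-point $q\in e_\infty(T)$, and put $F=k((z))$.

### Step 1. An arc through a given point

Let $x\in X(k)$, and let $T_q$ be a component of $e_\infty^{-1}(q)$. The map $e_0:T_q\to X$ is smooth, hence dominant. Extend it to a proper, hence surjective, morphism $\overline T_q\to X$ from a variety containing $T_q$ as an open subset.

Choose an irreducible curve in $\overline T_q$ which meets $T_q$ and passes through a point over $x$. Normalizing and completing, we get $\tau\in T(F)$ such that

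* $e_\infty(\tau)=q$;
* $\gamma=e_0(\tau)\in U(F)$ extends to a point of $X(k[[z]])$ with $\gamma(0)=x$.

### Step 2. Local models

For a tuple of variables $y$, let $F\{y\}$ be the ring of power series over $F$ with positive radius of convergence. This ring is local and Henselian. It is the increasing union of the Tate algebras
$$k[y'][[z]][1/z],\qquad y=z^My',\quad M\ge0.$$

Let $a,b$ be $n$-tuples of variables. Étale coordinates on $U$ give an analytic chart $G(a)\in U(F\{a\})$ centred at $\gamma$. Étale coordinates at $q$, defined over $k$, give a chart $H(b)\in U(k[[b]])$ centred at $q$.

Choose an affine neighbourhood $W\subset X$ of $x$. Choose $h\in\mathcal O(W)$ vanishing on $W\setminus U$ with $h(\gamma)\ne0$. After replacing $a$ by $z^{M_0}a$ with $M_0\gg0$, we have
$$G\in W(k[a][[z]]),\qquad G\equiv x \pmod z,\qquad h(G)\in h(\gamma)\bigl(1+z\,k[a][[z]]\bigr).\tag{1}$$
Indeed, this rescaling makes the nonconstant terms of any given convergent series divisible by as high a power of $z$ as we wish.

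Since $e$ is smooth and $F\{a,b\}$ is Henselian, there is $\Theta\in T(F\{a,b\})$ with
$$\Theta(0,0)=\tau,\qquad e(\Theta(a,b))=(G(a),H(b)).$$
Now express the curve $\Theta(a,b)$ near $0$ and near $\infty$ in the two charts. This gives $\alpha,\beta\in F\{a,b,u\}^n$ with
$$\begin{aligned}\Phi(\Theta(a,b),u)&=G\bigl(a+u\,\alpha(a,b,u)\bigr),\\ \Phi(\Theta(a,b),1/u)&=H\bigl(b+u\,\beta(a,b,u)\bigr).\end{aligned}\tag{2}$$

Put $(a,b,u)=z^M(a',b',u')$. For $M\gg0$, the objects $\Theta,\alpha,\beta$ are defined over $k[a',b',u'][[z]][1/z]$. The arguments of $G$ and $H$ in (2) then lie in $z\,k[a',b',u'][[z]]$, and (2) holds over this Tate algebra.

Do this for each $x=x_i$, with a common $M$. Denote the results by $G_i,\Theta_i,\alpha_i,\beta_i$.

### Step 3. Patching

We may assume $P\subset\mathbb A^1$. Let $w$ be the coordinate on $\mathbb A^1$, and put $z_i=w-p_i$. We work in rigid geometry [FP] over $K=k((t))$, where $|p_i-p_j|=1$ for $i\neq j$. The affinoids
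$$B_i=\{|z_i|\le|t|^3\},\qquad A_i=\{|t|^3\le|z_i|\le|t|\},\qquad \Omega=\mathbb P^1\setminus\bigcup_i\{|z_i|<|t|\}$$
form an admissible cover of $\mathbb P^1_K$. Their only overlaps are the circles $I_i=B_i\cap A_i$ and $J_i=A_i\cap\Omega$. All norms below are supremum norms.

In a series in $k[y'][[z]]$, we may substitute an affinoid function of norm $<1$ for $z$ and functions of norm $\le1$ for $y'$. Put $\delta=|t|^{3M}$. Substituting $z=z_i$ makes $\Theta_i,\alpha_i,\beta_i$ analytic on
$$A_i\times\{|a|,|b|,|u|\le\delta\},$$
and (2) holds there.

For $N\geq 3M$ put $u_i=(z_i/t^2)^N$. Then $|u_i|=|t|^N$ on $I_i$, and $|u_i^{-1}|=|t|^N$ on $J_i$. To prove very freeness later, we let all functions depend analytically on an extra parameter $s$ in the $n$-dimensional polydisc $|s|\le|t|^N$.

We look for $n$-tuples of analytic functions $\xi_i$ on $B_i$, $a_i$ and $b_i$ on $A_i$, and $\eta$ on $\Omega$, with $\eta(\infty)=0$. They should have norm at most $\delta$ and satisfy
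$$\begin{aligned}\xi_i-a_i&=u_i\,\alpha_i(a_i,b_i,u_i)&&\text{on }I_i,\\ \eta-b_i&=u_i^{-1}\beta_i(a_i,b_i,u_i^{-1})-s&&\text{on }J_i.\end{aligned}\tag{3}$$
Write (3) as $dv=Q_N(v)$, where $v=(\xi_i,a_i,b_i,\eta)$.

The linear map $d$ has a right inverse $R$ of norm at most $1$. To see this, split a Laurent series in $z_i$ as $\lambda=\lambda^++\lambda^-$, where $\lambda^-$ collects the negative powers. Given $\lambda_i$ on $I_i$ and $\mu_i$ on $J_i$, set
$$\xi_i=\lambda_i^+,\qquad a_i=-\lambda_i^-,\qquad \eta=\sum_j\mu_j^-,\qquad b_i=-\mu_i^++\sum_{j\ne i}\mu_j^-.$$

On the ball $\|v\|\le\delta$, both the norm and the Lipschitz constant of $Q_N$ are at most $c|t|^N$, with $c$ independent of $N$. For large $N$, the map $RQ_N$ is therefore a contraction of this ball. Its fixed point solves (3).

By (2) and (3), the maps
$$G_i(\xi_i)\ \text{ on }B_i,\qquad \Phi(\Theta_i(a_i,b_i),u_i)\ \text{ on }A_i,\qquad H(s+\eta)\ \text{ on }\Omega$$
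agree on the overlaps. They define an analytic family of maps $f_s:\mathbb P^1_K\to X_K$. The map $f_0$ is algebraic by rigid GAGA.

By construction, $f_s$ sends $A_i$ and $\Omega$ into $U$. By (1), $f_s(p_i)=x_i$. Also by (1), the function $h$ chosen for $x_i$ pulls back on $B_i$ to a power of $z_i$ times a unit. Hence $f_s(\mathbb P^1\setminus P)\subset U$.

Suppose that all $x_i$ lie in $U$. The derivatives $\partial f_s/\partial s_j$ at $s=0$ are sections of $f_0^*T_U$ vanishing at $p_1$. They span the fibre at $\infty$, because $f_s(\infty)=H(s)$. So every summand of $f_0^*T_U$ has positive degree, and $f_0$ is very free.

### Step 4. Specialization

The map $f_0$ is defined over a finitely generated $k$-subalgebra $R_0\subset K$. After localizing $R_0$, it sends $(\mathbb P^1\setminus P)\times\operatorname{Spec}R_0$ into $U$, by Chevalley's theorem. If $f_0$ is very free, we may also assume that every fibre is very free. Specializing at a $k$-point of $\operatorname{Spec}R_0$ proves Theorem B. ∎

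### Campana curves

Let $D_j$ be finitely many prime divisors on a smooth complex variety $U$, and let $m_j\ge2$ be integers. A rational curve in $U$ not contained in $D=\bigcup D_j$ is a *Campana curve* if all its nonzero contact orders with $D_j$ are at least $m_j$.

**Corollary 3.1.** *Suppose that some family of Campana curves joins two general points of $U$. Then every finite subset of $U$ lies on a Campana curve.*

By [CT2, Theorem 0.1], the hypothesis holds if $U$ is projective, $\Delta=\sum(1-1/m_j)D_j$, the pair $(U,\Delta)$ is klt, and $-(K_U+\Delta)$ is nef and big.

*Proof.* Let $\Phi:T\times\mathbb P^1\to U$ now be a family of Campana curves with $e$ dominant. After shrinking $T$, we may assume that $e$ is smooth, that $e(T)\subset(U\setminus D)^2$, and that all components of $\Phi^*D_j$ have multiplicity at least $m_j$.

Steps 1–3 use only the smoothness of $e$, so they apply to this family with $X=U$. In Step 1, replace $\tau(z)$ by $\tau(z^m)$, where $m=\max m_j$. In Step 2, choose $W$ so that each $D_j$ has an equation on $W$, and impose the last condition of (1) on these equations too.

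Then $f_0$ meets $D$ on $B_i$ at most at $p_i$, with orders divisible by $m$. It does not meet $D$ on $\Omega$. On $A_i$ it factors through the smooth variety $T\times\mathbb P^1$, so its nonzero contact orders with $D_j$ there are at least $m_j$. A general specialization preserves contact orders. ∎

## 4. Gluing over the complex numbers

From now on $k=\mathbb C$. Over $\mathbb C$ we need the family of rational curves only near a circle, and such families can be found by topological arguments.

**Proposition 4.1.** *Assume that $X$ is smooth. Let $C$ be a compact connected Riemann surface and $P\subset C$ a finite set. Let $\Gamma_1,\dots,\Gamma_l\subset C\setminus P$, with $l\ge1$, be disjoint circles of the form $\Gamma_j=\{|z_j|=1\}$, where $z_j$ is a holomorphic coordinate on an annular neighbourhood of $\Gamma_j$.*

*Let $\varphi:C\setminus\bigcup\Gamma_j\to X$ be holomorphic, with $\varphi^{-1}(X\setminus U)\subset P$. Suppose that there are holomorphic maps $\tau_j$ from neighbourhoods of $\Gamma_j$ to $T$ such that, near $\Gamma_j$,*
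$$\varphi=e_0\tau_j\ \text{ for }|z_j|<1,\qquad \varphi=e_\infty\tau_j\ \text{ for }|z_j|>1.$$
*Then for every $m$ there is a morphism $f:C\to X$ with $f(C\setminus P)\subset U$ and with the same $m$-jets as $\varphi$ along $P$.*

*Proof.* For each $p\in P$, choose a holomorphic function $h_p$ near $\varphi(p)$ which vanishes on $X\setminus U$ and satisfies $h_p\circ\varphi\not\equiv0$. We may assume $m>\operatorname{ord}_p(h_p\circ\varphi)$ for all $p$.

**The cut surface.** Fix $\rho<1$ close to $1$, and put
$$A_j=\{\rho^2<|z_j|<\rho^{-2}\},\qquad C_*=C\setminus\bigcup_j\{\rho\le|z_j|\le\rho^{-1}\}.$$
We take the $\overline A_j$ disjoint from one another and from $P$, and inside the domains of the $\tau_j$. The intersection $C_*\cap A_j$ consists of two collars: $A_j^0$, where $|z_j|<\rho$, and $A_j^\infty$, where $|z_j|>\rho^{-1}$.

Form a Riemann surface $S$ by attaching two copies of each $A_j$ to $C_*$, one along $A_j^0$ and the other along $A_j^\infty$. Write $z^0,z^\infty\in S$ for the two copies of $z\in A_j$. Lengthening the free ends slightly gives a surface $S'\Supset S$ with no compact component. The map $\varphi|_{C_*}$ extends to $\hat\varphi:S'\to X$, by $e_0\tau_j$ on the first copy and by $e_\infty\tau_j$ on the second.

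**Charts.** There are a ball $\mathbb B\subset\mathbb C^n$ and a holomorphic map $G(y,a)\in X$, defined for $y$ near $\overline S$ and $a\in\mathbb B$, such that $G(y,0)=\hat\varphi(y)$ and each $G(y,\cdot)$ is an open embedding.

This is standard (see [Fo, Chapter 3]). The graph of $\hat\varphi$ has a Stein neighbourhood by Siu's theorem. The bundle $\hat\varphi^*T_X$ is trivial because $S'$ is an open Riemann surface. Extend a frame to vertical holomorphic vector fields on the Stein neighbourhood, and compose their flows.

The same construction gives charts on $T$ along $\tau_j$. In these charts, $e$ becomes a family of germs of submersions $(\mathbb C^{d_j},0)\to(\mathbb C^{2n},0)$, parametrized by an annulus. Since the annulus is Stein, their differentials at $0$ have a holomorphic right inverse. The inverse function theorem now gives a holomorphic map $\Theta_j(z,a,b)\in T$, for $z$ near $\overline A_j$ and small $a,b$, with
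$$\Theta_j(z,0,0)=\tau_j(z),\qquad e(\Theta_j(z,a,b))=\bigl(G(z^0,a),G(z^\infty,b)\bigr).$$

As in (2), there are $\delta>0$ and holomorphic maps $\alpha_j,\beta_j$, defined near $\overline A_j\times\{|a|,|b|,|u|\le2\delta\}$, with
$$\begin{aligned}\Phi(\Theta_j(z,a,b),u)&=G\bigl(z^0,a+u\,\alpha_j(z,a,b,u)\bigr),\\ \Phi(\Theta_j(z,a,b),1/u)&=G\bigl(z^\infty,b+u\,\beta_j(z,a,b,u)\bigr).\end{aligned}\tag{4}$$

**The equations.** Let $\mathcal E$ be the Banach space of tuples $v=(\xi,a_j,b_j)$ of bounded holomorphic $\mathbb C^n$-valued functions. Here $a_j,b_j$ are defined on $A_j$, while $\xi$ is defined on $C_*$ and has zero $m$-jets along $P$. Let $\mathcal F$ be the Banach space of bounded holomorphic $\mathbb C^n$-valued functions on the union of the collars. Consider the equations
$$\begin{aligned}\xi-a_j&=z_j^N\,\alpha_j(z_j,a_j,b_j,z_j^N)&&\text{on }A_j^0,\\ \xi-b_j&=z_j^{-N}\beta_j(z_j,a_j,b_j,z_j^{-N})&&\text{on }A_j^\infty.\end{aligned}\tag{5}$$
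Write them as $dv=Q_N(v)$. For large $N$, the Cauchy estimates bound both the norm and the Lipschitz constant of $Q_N$ on $\{\|v\|\le\delta\}$ by $c\rho^N$, with $c$ independent of $N$.

**The map $d:\mathcal E\to\mathcal F$ is surjective.** Choose a smooth function $\chi$ on $S$ which is $0$ outside the attached annuli and $1$ outside $C_*$, and whose differential has compact support in the collars.

Given $\lambda\in\mathcal F$, solve $\bar\partial \psi=\lambda\,\bar\partial\chi$ on the open Riemann surface $S'$. The solution is holomorphic near $P$. After subtracting a holomorphic function on $S'$, we may assume that $\psi$ has zero $m$-jets along $P$. It is bounded on $S$, since $S\Subset S'$.

Take $\xi=\chi\lambda-\psi$ on $C_*$. Take $a_j$ and $b_j$ to be $(\chi-1)\lambda-\psi$ on the two copies of $A_j$. The products with $\lambda$ are extended by zero. This tuple lies in $\mathcal E$ and maps to $\lambda$.

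**Solving (5).** By the open mapping theorem, there is a constant $\kappa$ such that every $\lambda\in\mathcal F$ has a preimage of norm at most $\kappa\|\lambda\|$. It does not depend on $N$, because $d$ does not. Put $v_0=0$, and choose $v_{\nu+1}$ inductively so that
$$dv_{\nu+1}=Q_N(v_\nu),\qquad \|v_{\nu+1}-v_\nu\|\le\kappa\,\|Q_N(v_\nu)-dv_\nu\|.$$
Then $\|v_{\nu+1}-v_\nu\|\le(\kappa c\rho^N)^{\nu+1}$. For large $N$, the sequence stays in the $\delta$-ball and converges to a solution of (5) of norm at most $2\kappa c\rho^N$.

By (4) and (5), the maps
$$G(y,\xi(y))\ \text{ on }C_*,\qquad \Phi\bigl(\Theta_j(z_j,a_j,b_j),z_j^N\bigr)\ \text{ on }A_j$$
glue to a holomorphic, hence algebraic, map $f_N:C\to X$. It has the required jets and sends each $A_j$ into $U$. Moreover, $f_N\to\varphi$ uniformly on $C_*$.

**The map avoids $X\setminus U$ away from $P$.** Around each $p\in P$, take a small closed disc on which $h_p\circ\varphi$ has no zero except possibly $p$. For large $N$, Rouché's theorem shows that $h_p\circ f_N$ and $h_p\circ\varphi$ have the same number of zeros in the disc. They also have the same order at $p$. So $f_N$ sends the punctured disc into $U$.

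The complement in $C$ of the open discs and the annuli $A_j$ is compact, and $\varphi$ sends it into $U$. Hence so does $f_N$ for large $N$. ∎

## 5. Joining homotopic loops by rational curves

**Lemma 5.1.** *There is a component $T'$ of $T$ such that $e_0:T'\to U$ is surjective and has geometrically connected generic fibre.*

*Proof.* By Theorem B, $e_0(T)=U$. Since $e_0$ is open, there is a finite union $T_1$ of components of $T$ with $e_0(T_1)=U$.

Let $\eta=\operatorname{Spec}L$ be the generic point of $U$, and let $(T_1)_\eta$ be the generic fibre of $e_0$. Choose a finite reduced subscheme $\Sigma\subset(T_1)_\eta$ meeting every connected component. Then $\Sigma_{\bar L}$ meets every component of $(T_1)_{\bar\eta}$.

Embed $\Sigma$ in $\mathbb P^1_L\setminus\{0\}$. Let $\mathcal C\to\mathbb A^1_L$ be the blow-up of $\mathbb P^1_L\times\mathbb A^1_L$ along $\Sigma\times\{0\}$. Its special fibre is a comb with handle $\mathbb P^1_L$ and teeth $\mathbb P^1_\Sigma$. Parametrize the teeth so that each is attached at its point $0$.

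Map the handle constantly to $\eta\in U(L)$, and map the teeth by the curves that $\Sigma$ parametrizes. This defines a morphism $f:\mathcal C_0\to U_L$ over $L$.

Consider any map $f'$ from the geometric comb which is constant on the handle and very free on the teeth. Let $o$ be the point $0$ of the handle, and let $p$ be a smooth point of the comb lying on a tooth. Then
$$H^1\bigl(f'^*T_U(-o-p)\bigr)=0.\tag{6}$$
Indeed, the restriction of this sheaf to the handle is $\mathcal O(-1)^n$. The kernel of the restriction map is a sum, over the teeth, of ample bundles twisted by $\mathcal O(-1)$ or $\mathcal O(-2)$.

Let $\mathcal H\to\mathbb A^1_L$ be the scheme of maps from fibres of $\mathcal C$ to $U_L$ which send $0$ to $\eta$. By (6) and deformation theory [K1, II.1.7], every such $f'$ with $f'(o)=\eta$ has the following properties:

* $\mathcal H\to\mathbb A^1_L$ is smooth at $f'$;
* nearby maps with smooth domain are very free;
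* $f'$ can be smoothed in $\mathcal H_{\bar L}$ so that the curves still pass through $f'(p)$.

Let $\mathcal H^\circ$ be the connected component of the smooth locus of $\mathcal H\to\mathbb A^1_L$ which contains $f$. It is smooth and has an $L$-point, so it is geometrically irreducible. A dense open subset of $\mathcal H^\circ$ maps to $T_\eta$, and lands in $T'_\eta$ for a single component $T'$ of $T$. The connected scheme $T'_\eta$ thus receives a map from a nonempty geometrically connected scheme. So it is geometrically connected.

It remains to prove surjectivity. Let $x\in U(\mathbb C)$. Some curve of $T_1$ sends $\infty$ to $x$. Since $e$ is smooth, some point of $(T_1)_{\bar\eta}$ does so too. This point lies in the same connected component of $(T_1)_{\bar\eta}$ as one of the teeth of $f$.

Moving that tooth within the component gives a comb $f'\in\mathcal H^\circ(\bar L)$ with a tooth passing through $x$ at its point $\infty$. Smoothing $f'$ while keeping it through $x$ gives a point of $T'(\bar L)$ whose curve contains $x$. After reparametrization, we conclude that $x\in e_0(T')$. ∎

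By generic topological triviality [Ve, Corollaire 5.1], there is a dense affine open subset $V\subset U$ over which $e_0:T'\to U$ is a topological fibre bundle with connected fibres. Fix such a $V$.

**Proposition 5.2.** *Let $\varphi^0,\varphi^\infty$ be holomorphic maps from a neighbourhood of the unit circle $S^1\subset\mathbb C$ to $V$. Suppose that their restrictions to $S^1$ are freely homotopic in $U$. Then there are holomorphic maps $\tau_1,\dots,\tau_l$ from a neighbourhood of $S^1$ to $T$ with*
$$e_0\tau_1=\varphi^0,\qquad e_\infty\tau_j=e_0\tau_{j+1}\quad(1\le j<l),\qquad e_\infty\tau_l=\varphi^\infty.$$

*Proof.* The algebraic set $U\setminus V$ has real codimension at least two. By transversality, there is a smooth homotopy $S^1\times[0,1]\to U$ between the two loops under which only finitely many points map to $U\setminus V$.

Every loop $\lambda$ in this homotopy lifts through $e_0$ to a continuous loop $\tilde\lambda$ in $T'$. To see this, choose a nonempty finite subset of $S^1$ containing $\lambda^{-1}(U\setminus V)$. Lift $\lambda$ near these points, using that $e_0:T'\to U$ is a surjective submersion. Over each remaining interval, the pulled-back bundle is trivial with path-connected fibre. So the lifts can be joined.

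Put $\mu=e_\infty\tilde\lambda$. Since $e$ is a submersion and $S^1$ is compact, the loop $(\lambda',\mu)$ in $U\times U$ lifts to $T$ whenever $\lambda'$ is uniformly close to $\lambda$. Reparametrizing by $u\mapsto1/u$ shows that $(\mu,\lambda')$ lifts as well. Thus any two loops near $\lambda$ are joined by a chain of two loops in $T$.

By compactness of $[0,1]$, for some $l$ the loop $(\varphi^0,\varphi^\infty)|_{S^1}$ lifts continuously to the space of chains
$$T^{(l)}=T\times_U\cdots\times_UT.$$

The endpoint map $T^{(l)}\to U\times U$ is a holomorphic submersion. Its pullback $\pi:E\to S^1$ is therefore a real-analytic submersion with a continuous section. Approximate this section by a smooth one. Then approximate the smooth section in the $C^1$ topology by a real-analytic map $\sigma:S^1\to E$, using the Grauert–Morrey embedding theorem.

The map $\pi\sigma$ is a real-analytic diffeomorphism of $S^1$, so $\sigma\circ(\pi\sigma)^{-1}$ is a real-analytic section. The resulting loop in $T^{(l)}$ extends holomorphically to a neighbourhood of $S^1$. The required equalities persist there by the identity theorem. ∎

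## 6. Proof of Theorem C

**Reductions.** Take a resolution of $X$ which is an isomorphism over $U$. Germs and curves meeting $U$ lift uniquely. Affine coordinates on the resolution near the lift of $\gamma_i$ are quotients of regular functions on $X$ near $\gamma_i(p_i)$, with denominators that do not vanish identically on $\gamma_i$. So a germ agreeing with $\gamma_i$ to sufficiently high order has a lift agreeing with that of $\gamma_i$ to any prescribed order. We may therefore assume that $X$ is smooth.

The class $c(\gamma)$ depends only on a finite jet of $\gamma$. Indeed, let $h$ be a local function vanishing on $X\setminus U$ with $h\circ\gamma\not\equiv0$. Suppose that $\gamma'$ agrees with $\gamma$ to order greater than $\operatorname{ord}(h\circ\gamma)$. In a chart, the functions $h((1-s)\gamma+s\gamma')$, for $0\le s\le1$, all have the same leading term. They are therefore nonzero on a small circle, and $c(\gamma')=c(\gamma)$.

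**(i) implies (ii).** Take $m$ large. The map $f:C\setminus P\to U$ sends a small loop around $p_i$ into the class $c(\gamma_i)$. The standard relation in $\pi_1(C\setminus P)$ gives (ii).

**(ii) implies (i).** Fix $m$. In a chart, add to $\gamma_i$ a general vector times a high power of the local parameter. This changes neither its $m$-jet nor its class. It ensures that $\gamma_i$ maps a punctured neighbourhood of $p_i$ into $V$.

Choose a finite, connected, piecewise smooth graph $\Lambda\subset C\setminus P$, not a point, whose complement consists of $r$ open discs, each containing one $p_i$. It is a deformation retract of $C\setminus P$. By uniformization, the disc containing $p_i$ has a coordinate $w_i$ identifying it with the unit disc, with $w_i(p_i)=0$.

By (ii), there is a homomorphism $\pi_1(C\setminus P)\to\pi_1(U)$ sending the loop around $p_i$ into $c(\gamma_i)$. The map $\pi_1(V)\to\pi_1(U)$ is surjective and $\Lambda$ is a graph. So this homomorphism is induced by a continuous map $\Lambda\to V$.

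Embed $V$ as a closed submanifold of an affine space. It is a holomorphic retract of a neighbourhood, by the Docquier–Grauert theorem [Fo, Chapter 3]. By the Bishop–Mergelyan theorem [Bi], continuous functions on $\Lambda$ are uniform limits of functions holomorphic near $\Lambda$. Approximating and then retracting, we get a holomorphic map $\sigma$ from a neighbourhood of $\Lambda$ to $V$ which induces the same homomorphism up to conjugacy.

Choose $R<1$ so that $\sigma$ is defined near $C\setminus\bigcup_i\{|w_i|<R\}$. Its restriction to $\{|w_i|=R\}$ has class $c(\gamma_i)$. View $\gamma_i$ as a function of $w_i$. Choose $0<\varepsilon<R$ so that $\gamma_i$ is defined for $|w_i|<2\varepsilon$ and takes values in $V$ when $w_i\neq0$. Define
$$\varphi=\begin{cases}\gamma_i(w_i)&\text{for }|w_i|<\varepsilon,\\ \gamma_i(\varepsilon w_i)&\text{for }\varepsilon<|w_i|<R,\\ \sigma&\text{on }C\setminus\bigcup_i\{|w_i|\le R\}.\end{cases}$$

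At each of the $2r$ separating circles, the maps on the two sides extend holomorphically across the circle, with values in $V$. They restrict to loops of the same class $c(\gamma_i)$. Proposition 5.2 gives a chain $\tau_1,\dots,\tau_l$ joining them, defined near that circle.

Replace the circle by $l$ nearby concentric circles of increasing radii. Between the $j$-th and the $(j+1)$-st, redefine $\varphi$ to be $e_\infty\tau_j=e_0\tau_{j+1}$. Inside the first circle and outside the last, use the extensions of the original two maps.

The resulting map satisfies the hypotheses of Proposition 4.1 and equals $\gamma_i$ near $p_i$. That proposition gives the required morphism $f$. ∎
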